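# Finiteness of partially hyperbolic attractors in the $C^r$ topology and with several center directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider partially hyperbolic diffeomorphisms whose center splits into any number of dominated line bundles. We prove that those with infinitely many quasi-attractors lie in a set of infinite codimension. In particular, finiteness holds on a $C^r$-open and dense set for every $1\le r\le\infty$. We deduce that, in every dimension, a $C^1$-generic diffeomorphism far from homoclinic tangencies with finitely many sinks has finitely many quasi-attractors.

## 1. Introduction

Let $M$ be a closed manifold of dimension $\nu$. A *quasi-attractor* of a diffeomorphism $f$ is a nonempty, chain-transitive, invariant compact set with a basis of open neighborhoods $V$ such that $f(\overline V)\subset V$. Every attractor is a quasi-attractor.

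We say that an invariant compact set $K$ is of *type $k$* if it has a dominated splitting
$$T_KM=E^s\oplus E_1\oplus\dots\oplus E_k\oplus E^u,\qquad \dim E_i=1,\tag{1}$$
where $E^s$ is uniformly contracted (possibly zero) and $E^u\neq0$ is uniformly expanded. Let $\mathrm{PH}^r_k$ be the open set of $C^r$ diffeomorphisms for which $M$ is of type $k$. Let $\mathcal T$ be the set of diffeomorphisms with a homoclinic tangency.

### Known results

Bonatti and Palis conjectured that finiteness of quasi-attractors holds on an open and dense subset of $\mathrm{Diff}^1(M)\setminus\overline{\mathcal T}$.

Crovisier, Potrie and Sambarino [CPS] proved finiteness on a $C^1$-open and dense subset of $\mathrm{PH}^1_1$ (with $E^s\ne0$), together with a local version. In dimension three they reduced the conjecture to the finiteness of sinks.

Crovisier and Potrie [CP] have recently refined this picture, still for $r=k=1$. They note that the perturbation techniques are known only in the $C^1$ topology, and ask about $C^r$ versions [CP, Question 1].

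In higher regularity, finiteness follows from results on physical measures under additional hypotheses. Examples are certain skew products with circle fibers [VY], and systems whose ergodic Gibbs $u$-states have no zero center exponent [CM]. I know of no earlier proof that finiteness is dense in $\mathrm{PH}^r_k$ when $r\ge2$ or $k\ge2$.

### New results

A *$C^r$ family* is a $C^r$ map $[0,1]^\ell\times M\to M$, $(a,p)\mapsto f_a(p)$, in which every $f_a$ is a diffeomorphism. The case $\ell=0$ is that of a single diffeomorphism.

**Theorem 1.** *There is a countable union $\mathcal E$ of closed subsets of $\mathrm{Diff}^1(M)$ with the following properties.*

*(a) For all $r\in\{1,2,\dots,\infty\}$ and $\ell\ge0$, the $C^r$ families such that $f_a\notin\mathcal E$ for every $a\in[0,1]^\ell$ form a dense $G_\delta$ set.*

*(b) If $f\notin\mathcal E$, then every set of type $k$, for any $k$, contains only finitely many quasi-attractors.*

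*(c) If $f\notin\mathcal E$ and $K$ is of type $1$, there are an integer $N$ and a neighborhood $V$ of $K$ such that every diffeomorphism $C^1$-close to $f$ has at most $N$ quasi-attractors contained in $V$.*

Property (a) is what we mean by infinite codimension. Without an assumption such as (1), generic families can have infinitely many sinks at every parameter [B].

**Corollary 2.** *Let $1\le r\le\infty$.*

*(i) For every $k$, the number of quasi-attractors is finite and locally constant on a $C^r$-open and dense subset of $\mathrm{PH}^r_k$.*

*(ii) In $\mathrm{PH}^r_1$, it is finite on a $C^1$-open and $C^r$-dense set. For an open and dense set of $C^r$ families in $\mathrm{PH}^r_1$, it is bounded over all parameters.*

**Corollary 3.** *In any dimension, a generic $f\in\mathrm{Diff}^1(M)\setminus\overline{\mathcal T}$ with finitely many sinks has finitely many quasi-attractors. Every $f$ in an open and dense subset of $\mathrm{Diff}^1(M)\setminus\overline{\mathcal T}$ either has finitely many quasi-attractors or is accumulated by diffeomorphisms with infinitely many sinks.*

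The finiteness of sinks far from tangencies was announced by Crovisier, Pujals and Sambarino (see [C, Theorem 4.1]). It is neither used nor proved here. Combined with Corollary 3, it would give the Bonatti–Palis conjecture in every dimension.

### Method

An infinite family of quasi-attractors yields unstable laminations with an almost neutral center direction (§2). The bundle below this direction need not be contracted uniformly over the family. A counting argument nevertheless finds stable connections of uniform size. A crossing argument then produces two jointly integrable unstable plaques (§4). Finally, such a pair of plaques imposes infinitely many independent conditions on a perturbation, while at each scale there are only polynomially many pairs to consider (§5).

The crossing argument and the use of unstable entropy adapt ideas of [CPS]. Perturbing stable–unstable quadrilaterals is a classical tool for accessibility [DW, LZ]. Parameter exclusion by counting orbits is in the spirit of [T, KH].

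## 2. Reduction to an almost neutral center

When the map $g$ is understood, we write $p_n=g^n(p)$. We put $S_n\phi(p)=\sum_{0\le i<n}\phi(p_i)$ and $S_{-n}\phi(p)=-S_n\phi(p_{-n})$. The conorm of a linear map is denoted by $\mathbf m$.

We use the following standard facts about a dominated splitting $G\oplus F$ over an invariant compact set.

**(S1)** The splitting extends continuously to nearby invariant sets of $C^1$-nearby maps [BDV]. Any dominated splitting has a continuous metric in which the bundles are orthogonal and domination holds in one step [Go].

**(S2)** If $F$ is uniformly expanded, there are strong unstable leaves $W^u(p)$ tangent to $F$. Local leaves depend continuously, in the $C^1$ topology, on the point and the map [HPS]. We write $d^u$ for the leaf distance and $W^u_\rho(p)$ for closed leaf balls. A *lamination* is a nonempty invariant compact set, with such a splitting, that contains the leaf of each of its points.

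**(S3)** Let $c>0$. If
$$\prod_{0\le i<n}\|Dg|G(p_i)\|\le e^{-cn}\quad\text{for all }n\ge1,\tag{2}$$
then the stable set of $p$ contains a disc centered at $p$ and tangent to $G(p)$. Its size and geometry are uniform for fixed $c$, also for nearby maps [ABC, §8]. The symmetric statement gives unstable discs. By the maximal ergodic theorem, (2) holds on a set of positive $\mu$-measure if $\mu$ is ergodic and $\int\log\|Dg|G\|\,d\mu<-c$.

**(S4)** (Liao–Gan shadowing [Ga].) Suppose that $F$ is expanded, and dominates $G$, in one step. If a recurrent point $p$ satisfies (2), there are periodic orbits which, over one full period, shadow an initial segment of the orbit of $p$ arbitrarily closely.

Distinct quasi-attractors are disjoint, and a quasi-attractor contains the unstable set of each of its points. No orbit is forward asymptotic to two disjoint invariant compact sets.

**Definition.** Let $\Lambda$ be a lamination of $f$ with splitting $G\oplus F$, where $F\ne0$. An *accumulation* at $(f,\Lambda)$ consists of maps $f_j\to f$ in $\mathrm{Diff}^1(M)$ and finite families $\mathcal L_j$ of pairwise disjoint laminations of $f_j$. Their leaves have dimension $\dim F$, and
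$$\#\mathcal L_j\to\infty,\qquad \max_{L\in\mathcal L_j}d_{\rm Hausdorff}(L,\Lambda)\to0.$$
The accumulation is *neutral* if there is a dominated splitting $G=E\oplus E^c$, with $\dim E^c=1$, such that:

- every invariant measure on $\Lambda$ has center exponent $\chi^c\ge0$;
- for each $\tau>0$ and all large $j$, every invariant measure on every $L\in\mathcal L_j$ has $\chi^c\le\tau$.

**Lemma 4.** *In any accumulation, $G\neq0$, and no ergodic measure on $\Lambda$ has only negative exponents along $G$.*

*Proof.* If $G=0$, the leaves are connected components of $M$, so $\#\mathcal L_j$ is bounded.

Suppose that such a measure exists. For a suitable iterate of $f$, (S3) gives a recurrent point $p\in\Lambda$ to which (S4) applies. The shadowing periodic points are hyperbolic and satisfy (2) with $c/2$. So the stable manifold of one of them, say $q$, meets $W^u_{\rm loc}(p)$ transversally.

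For large $j$, every $L\in\mathcal L_j$ then meets the stable manifold of the continuation of $q$, and hence contains that continuation. This contradicts disjointness. ∎

**Proposition 5.** *If the conclusion of Theorem 1(b) or 1(c) fails for $f$, there is a neutral accumulation at some $(f,\Lambda)$.*

*Proof.* Use the metric of (S1) for the splitting (1).

*Failure of (c).* There are $f_j\to f$ with at least $j$ quasi-attractors in the $1/j$-neighborhood of $K$. These are laminations tangent to $E^u$. By compactness of the Hausdorff topology, a subsequence and suitable subfamilies form an accumulation. Lemma 4 gives $\chi^c\ge0$ on its limit $\Lambda$.

Fix $c>0$. A quasi-attractor in $\mathcal L_j$ that carries a measure with $\chi^c>c$ contains, by (S3), an unstable disc of uniform size tangent to $E_1\oplus E^u$. The centers of two such discs, in different quasi-attractors, cannot be too close: the strong stable disc of one center would meet the other disc. So the number of these quasi-attractors is bounded independently of $j$. Discard them, with $c=c_j\to0$ slowly enough. The remaining accumulation is neutral.

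*Failure of (b).* Let $Q_j\subset K$ be distinct quasi-attractors. For $0\le i\le k$ put
$$G_i=E^s\oplus E_1\oplus\dots\oplus E_i,\qquad F_i=E_{i+1}\oplus\dots\oplus E_k\oplus E^u.$$
Let $i$ be minimal such that, along a subsequence, $Q_j$ contains a lamination $L_j$ tangent to $F_i$, and $L_j$ converges to a lamination $\Lambda$ tangent to $F_i$. The index $k$ has this property.

The families $\{L_j,\dots,L_{2j}\}$ form an accumulation with $f_j=f$. By Lemma 4, $i\ge1$, and all exponents on $\Lambda$ along $E^c:=E_i$ are nonnegative.

Put $\varphi=\log\|Df|E_i\|=\log\mathbf m(Df|F_{i-1})$. There is $\kappa>0$ with $\|Df|G_{i-1}\|\le e^{\varphi-\kappa}$. Suppose that the accumulation is not neutral. Then, along a subsequence, each $L_j$ carries an ergodic measure with $\int\varphi>2c$, for a fixed $c\in(0,\kappa)$. Define
$$H_c=\{p\in K: S_n\varphi(p_{-n})\ge cn\text{ for all }n\ge1\}.$$
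If $p\in H_c$ and $n\ge1$ is the first time with $S_n\varphi(p)\ge cn$, then $p_n\in H_c$.

We claim that this first time is bounded on $H_c\cap Q_j$, uniformly for large $j$. Otherwise there are points $p^j\in H_c\cap Q_j$, along a subsequence, converging to a point $p$ with $S_n\varphi(p)\le cn$ for all $n\ge1$. Since $c<\kappa$, the point $p$ has a stable disc tangent to $G_{i-1}$. The points $p^j$ have unstable discs of uniform size, tangent to $F_{i-1}$ and contained in $Q_j$. These meet the stable disc of $p$ for all large $j$, which is impossible.

The claim gives a constant $C$ such that, for large $j$, every $q\in Q_j$ whose backward orbit meets $H_c$ satisfies
$$S_n\varphi(q)\ge cn-C\qquad(n\ge0).\tag{3}$$

By (S3) and recurrence, choose $p\in L_j$ whose backward orbit visits $H_{2c}$ infinitely often. By (3), $F_{i-1}$ is uniformly expanded on the orbit closure of $p$. Consider the leaves tangent to $F_{i-1}$ through the orbit of $p$. They lie in $Q_j$. Each of their points is backward asymptotic to the orbit of $p$, so its backward orbit meets $H_c$.

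Thus (3) holds on the closure $L_j'$ of the union of these leaves, and on any Hausdorff limit of the $L'_j$. By (S2), all these sets are laminations tangent to $F_{i-1}$. This contradicts the minimality of $i$. ∎

## 3. The exceptional set

### Frames

Let $\Lambda$ be an invariant compact set of $f$ with a dominated splitting $E\oplus E^c\oplus F$. Assume that $\dim E^c=1$, that $F\ne0$, and that $\chi^c\ge0$ for all invariant measures on $\Lambda$. From now on $\varphi=\log\|Dg|E^c\|$, where $g$ is the map under consideration.

Start with the metric of (S1). Multiplying it by a positive function, we can replace $\varphi$ by a long Birkhoff average. This makes the negative part of $\varphi$ as small as we wish and does not affect domination. Then smooth the metric.

We obtain $\kappa\in(0,1)$, $\Delta\ge2$, a compact neighborhood $U$ of $\Lambda$, and a closed $C^1$-neighborhood $\mathcal U$ of $f$, with the following property.

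**(F1)** For $g\in\mathcal U$, the set $\Lambda_g=\bigcap_{n\in\mathbb Z} g^n(U)$ has a nearly orthogonal invariant splitting $E\oplus E^c\oplus F$, continuous in the map and the point, and
$$\|Dg^{\pm1}\|\le\Delta,\qquad \|Dg|E\|\le e^{\varphi-\kappa},\qquad \mathbf m(Dg|F)\ge e^\kappa\max(1,e^\varphi).$$

For $g$ in a $C^2$-bounded subset of $\mathcal U$, the splitting is uniformly $\theta$-Hölder, with $\theta\in(0,1)$ depending only on $\kappa$ and $\Delta$. This is the usual estimate: comparing $Dg^{\pm n}$ at $p$ and $q$ bounds the angles between the corresponding bundles by $C(e^{-\kappa n}+\Delta^{3n}d(p,q))$ for every $n\ge0$.

Fix an integer $b$ with $e^{\kappa b}\ge10$, and set
$$\sigma=\theta\kappa/4,\qquad \varepsilon=\min\{\sigma/100,\ 1/(100b\nu)\}.$$
Take $\gamma>0$ much smaller than $\varepsilon/\Delta$. Choosing $r_0\in(0,1)$ small and shrinking $U$ and $\mathcal U$, we also get:

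**(F2)** Let $g,\tilde g\in\mathcal U$ and $p\in\Lambda_g$. In exponential charts, on the ball of radius $10\Delta r_0$ about $p$, the metric is $\gamma$-close to Euclidean and $Dg$ is $\gamma$-close to $Dg(p)$. On this ball the splitting of $\tilde g$ is $\gamma$-close to the splitting of $g$ at $p$.

We call these data a *frame*. A frame *covers* every pair $(f',\Lambda')$ as above, with the same bundle dimensions, such that $f'\in\operatorname{int}\mathcal U$ and $\Lambda'\subset\operatorname{int}U$. Such pairs form a separable metric space, so countably many frames cover them all. We fix such a countable collection.

Within a frame, let $\Gamma_g=\{p\in\Lambda_g:W^u(p)\subset\Lambda_g\}$. The condition $p\in\Gamma_g$ is closed in $(g,p)$. By (F2), local leaves in $\Gamma_g$ are graphs of slope $O(\gamma)$ over $F$, and
$$d^u(p,q)\le5\Delta r_0\ \Longrightarrow\ d^u(p,q)\le\tfrac32d(p,q).\tag{4}$$
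This gives *leafwise expansivity*: if $d^u(p,q)\le3r_0$ and $d(p_n,q_n)\le2r_0$ for all $n\ge0$, then $p=q$.

### Flat pairs

Write $z\sim w$ if $d(z_n,w_n)\le r_0e^{-\kappa n/2}$ for all $n\ge0$. Let $m\ge1/r_0$ be an integer.

**Definition.** A point $x\in\Gamma_g$ is *$m$-neutral* if
$$|S_n\varphi(z)|\le m+\varepsilon|n|\quad\text{for all }n\in\mathbb Z\text{ and }z\in W^u_{1/m}(x).$$
Two $m$-neutral points $x,y$ form a *flat pair of level $m$* if, for every $z\in W^u_{1/m}(x)$, there is $w\in W^u_{r_0}(y)$ with $z\sim w$ and $d(z,w)\ge1/m$.

These conditions are closed in $(g,x,y)\in\mathcal U\times M^2$. Hence the set $\mathcal B_m$ of maps in $\mathcal U$ with a flat pair of level $m$ is $C^1$-closed. **We define $\mathcal E$ as the union of the sets $\mathcal B_m$ over all $m$ and all frames in our collection.**

By leafwise expansivity, $w=h(z)$ is unique and $h$ is injective. By uniqueness and compactness, $h(z)$ is continuous in $(g,x,y,z)$.

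### Two estimates

Let $p\in\Lambda_g$. Let $(q_n)$ be an orbit of $g$ and $(q_n')$ a $\delta$-pseudo-orbit, both within $3r_0$ of $(p_n)$ on some time interval. Decompose
$$v_n=\exp_{p_n}^{-1}q'_n-\exp_{p_n}^{-1}q_n$$
along the splitting, and put $s_n=|v_n^E|$ and $t_n=|v_n^c|+|v_n^F|$.

**Lemma 6.** *For $\alpha\in\{1,2\}$,*
$$t_{n+1}-\alpha s_{n+1}\ge e^{\varphi(p_n)-\varepsilon}(t_n-\alpha s_n)-C\delta.\tag{5}$$
*If $\delta=0$ and $t_n\le s_n$, then*
$$s_{n+1}\le e^{\varphi(p_n)-\kappa+\varepsilon}s_n.\tag{6}$$

*Proof.* By (F2), $v_{n+1}=Dg(p_n)v_n+O(\gamma(s_n+t_n)+\delta)$. Up to errors of this size, (F1) gives $t_{n+1}\ge e^{\varphi(p_n)}t_n$ and $s_{n+1}\le e^{\varphi(p_n)-\kappa}s_n$. The terms involving $\gamma$ are absorbed by the factors $e^{\pm\varepsilon}$, since $\gamma\ll\varepsilon/\Delta$ and $\varepsilon\ll\kappa$. ∎

**Lemma 7.** *For each $m$ there is $r_m>0$ with the following property. If $a\in\Lambda_g$ and $|S_n\varphi(a)|\le m+\varepsilon n$ for $n\ge0$, there is a graph $W^s(a)$ through $a$, over the $r_m$-ball of $E(a)$ and of slope at most $1/100$, such that:*

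- *every $q\in W^s(a)$ satisfies $q\sim a$;*
- *if $q\sim a$ and $d(q,a)\le r_m/2$, then $q\in W^s(a)$.*

*These graphs depend continuously on $(g,a)$.*

*Proof.* Extend the local maps along the orbit of $a$ to global Lipschitz-small perturbations of their linear parts. The graph transform [HPS] gives an invariant sequence of graphs over $E(a_n)$, through the origins, of slope at most $1/100$.

On these graphs, (6) gives $s_n\le e^{m-(\kappa-2\varepsilon)n}s_0$. If $s_0\le r_m$ with $r_m$ small, the orbit stays where the maps were not modified, and the first property holds.

Two points $q,q'\sim a$ with the same $E$-coordinate coincide. Indeed, (5) gives $t_n\ge e^{-m-2\varepsilon n}t_0$, whereas $t_n=O(e^{-\kappa n/2})$. This uniqueness gives the second property. Together with the Arzelà–Ascoli theorem, it gives continuity. ∎

## 4. Neutral accumulations produce flat pairs

Fix a neutral accumulation at $(f,\Lambda)$ and a frame of our collection covering it.

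**Proposition 8.** *There is $m$ such that, for all small $\rho>0$ and all large $j$, every $L\in\mathcal L_j$ contains $m$-neutral points $x,y$ with*
$$y\in W^s(x),\qquad \rho\le d(x,y)\le\Delta^b\rho.$$

*Proof.* **Constants.** Choose $P$ such that, for all small $\rho$, any set of diameter at most $\Delta^b\rho$ is a union of $P$ sets of diameter at most $\rho$. Choose $\beta\in(0,1/2)$ such that
$$P^{\beta N}\sum_{i\le\beta N}\binom Ni\le e^{N/10}\quad\text{for large }N.\tag{7}$$
Put $\tau=\beta\varepsilon/50$. Since $\chi^c\ge0$ on $\Lambda$, there is $N_0$ such that $\psi=\tau+N_0^{-1}S_{N_0}\varphi$ is positive on $\Lambda$.

Let $j$ be large, $g=f_j$ and $L\in\mathcal L_j$. There are $\eta\in(0,r_0)$ and $C_0$, independent of $j$ and $L$, such that on $L$:

- $\psi>0$, and $|\psi(p)-\psi(q)|\le\tau$ whenever $d(p,q)\le2\eta$;
- $|S_n\varphi|\le|S_n\psi|+\tau|n|+C_0$ for all $n\in\mathbb Z$.

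All invariant measures on $L$ have $\int\psi\le2\tau$. So, for some constant $C_L$,
$$S_n\psi\le3\tau n+C_L\quad\text{on }L,\qquad n\ge0.\tag{8}$$
We have no control on $C_L$, and the point is to make $m$ independent of it.

**A tree of orbits.** Call $p\in L$ *calm* if $S_{bn}\psi\le\varepsilon bn/2$ on $W^u_\eta(p)$ for all $n\ge1$. Fix $p^0\in L$. We construct sequences with $q^i\in W^u_\eta(p^i)$ and $p^{i+1}=g^b(q^i)$. Starting at $i=0$, apply the following rule.

- If $p^i$ is calm, call the time $i$ *free*. There are two choices for $q^i$: the point $p^i$, and a preassigned point at leaf distance $\eta/2$ from it. Apply the rule again at time $i+1$.
- Otherwise take a preassigned $q^i\in W^u_\eta(p^i)$ and $n\ge1$ with $S_{bn}\psi(q^i)>\varepsilon bn/2$. Set $q^l=p^l$ for $i<l<i+n$, and call the interval $[i,i+n)$ *forced*. Apply the rule again at time $i+n$.

Each run defines a point $x=\lim g^{-bi}(q^i)\in L$. Write $x^i=g^{bi}(x)$. Since $g^b$ expands leaves by at least $10$, we have $d^u(x^i,q^i)\le\eta/9$.

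Call an integer interval $[i,i+n)$ *heavy* for $x$ if $S_{bn}\psi(x^i)>\varepsilon bn/4$. Forced intervals are heavy, because the orbits of $x^i$ and $q^i$ stay $2\eta$-close during them. Call a time $i$ *bad* if $i$ or $i-1$ lies in a heavy interval, and *good* otherwise.

By (8), the lengths of heavy intervals are bounded in terms of $L$. The heavy intervals meeting $[-1,N)$ have a subfamily with the same union and multiplicity at most two. Since $\psi>0$, (8) bounds the size of this union by $24\tau N/\varepsilon+O_L(1)$. So for $N$ large, depending on $L$, every run has at most $\beta N$ bad times in $[0,N)$.

Let $i\ge0$ be good. Then $i$ is free, so $W^u_{\eta/3}(x^i)\subset W^u_\eta(p^i)$ with $p^i$ calm. Moreover, no interval $[i-n,i)$ is heavy. Using $\psi>0$ and the backward contraction of leaves, we get
$$|S_n\psi|\le\tfrac\varepsilon2(|n|+b)\quad\text{on }W^u_{\eta/3}(x^i),\qquad n\in\mathbb Z.$$
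Hence $x^i$ is $m$-neutral, for an $m$ depending only on the frame, $\eta$ and $C_0$.

**Counting.** Let $\rho<\eta/6$ be small. Prescribe the first $\lfloor N/2\rfloor$ free choices in all possible ways, and complete each run arbitrarily. These choices all occur before time $N$. We obtain a set $Z$ of $2^{\lfloor N/2\rfloor}$ points. If two runs first differ at time $i$, their points at that time are at leaf distance between $\eta/4$ and $\eta$. By (4), they are more than $\rho$ apart.

By pigeonholing, choose $Z_N\subset Z$ such that:

- all its points have the same bad times in $[0,N)$;
- $g^{bN}(Z_N)$ has diameter at most $e^{-N/(10\nu)}$, which is less than $\rho$ for large $N$;
- $\#Z\le Ce^{N/10}\sum_{i\le\beta N}\binom Ni\cdot\#Z_N$.

Now define $Z_N\supset Z_{N-1}\supset\dots\supset Z_0$ so that $\operatorname{diam}g^{bi}(Z_i)\le\rho$. The set $g^{bi}(Z_{i+1})$ has diameter at most $\Delta^b\rho$. If its diameter is at most $\rho$, put $Z_i=Z_{i+1}$. Otherwise make a *cut*, keeping a proportion at least $1/P$ of the points.

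By the separation of runs, $Z_0$ is a single point. If all cuts occurred at bad times, (7) would give $2^{\lfloor N/2\rfloor}\le Ce^{N/5}$, which is false for large $N$.

So some cut occurs at a good time. It provides two $m$-neutral points of $L$ at distance between $\rho$ and $\Delta^b\rho$. Their orbits stay $\Delta^b\rho$-close until a time $n_N\le bN$, at which they are $e^{-N/(10\nu)}$-close. Necessarily $n_N\to\infty$.

Apply (5) to this pair, with $\delta=0$ and $\alpha=1$. For each fixed $n$,
$$t_n-s_n\le C(n,m)\,e^{2\varepsilon bN}e^{-N/(10\nu)}\longrightarrow0\qquad(N\to\infty).$$
Any limit pair $(x,y)$ therefore consists of $m$-neutral points of $L$ and satisfies $t_n\le s_n$ for all $n\ge0$. By (6), $d(x_n,y_n)\le Ce^m\rho\,e^{-\kappa n/2}$. For $\rho$ small in terms of $m$, Lemma 7 gives $y\in W^s(x)$. ∎

**Proposition 9.** *The map $f$ belongs to $\mathcal E$.*

*Proof.* Put $R=\min(1/m,r_m)/10$ and apply Proposition 8 with $\rho\ll R$. Since $\#\mathcal L_j\to\infty$, along a subsequence we can choose two distinct laminations $L,L'\in\mathcal L_j$ whose pairs $(x,y)$ and $(x',y')$ converge to the same pair $(x_*,y_*)$. We omit the index $j$. The points $x_*,y_*$ are $m$-neutral for $f$, with $y_*\in W^s(x_*)$ and $d(x_*,y_*)\ge\rho$.

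Use the exponential chart at $x_*$, with coordinates $p=(p^e,p^c,p^u)\in E\times\mathbb R\times F$. If $p$ is one of these six points and $v\in F$ satisfies $|v|\le2R$, let $p[v]$ be the point of the local leaf of $p$ with last coordinate $p^u+v$.

For $a=p[v]$, the disc $W^s(a)$ contains the graph of a map
$$\zeta_a:\{|e|\le R\}\to\mathbb R\times F.$$
All these stable and unstable graphs have slope at most $1/10$. Define
$$D(a,p)=(p^c,p^u)-\zeta_a(p^e).$$
It vanishes only if $p\in W^s(a)$.

Fix $v_0\in F$ with $|v_0|\le\rho$, and let $B=\{v\in F:|v|\le R\}$. By the contraction principle, the $F$-component of $v\mapsto D(x_*[v_0],y_*[v])$ has a unique zero in $B$. *We claim that the center component also vanishes there.*

Suppose not, and orient the center so that it is positive. For large $j$, both maps
$$v\mapsto D(x[v_0],y'[v]),\qquad v\mapsto D(x'[v_0],y[v])\tag{9}$$
have positive center component wherever their $F$-component vanishes on $B$.

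For $s\in[0,1]$, put $e_s=(1-s)(y')^e+sy^e$ and define on $B$
$$\begin{aligned}
H^1_s(v)&=D\big(x[(1-s)v_0-sv],\ y'[(1-s)v]\big),\\
H^2_s(v)&=\zeta_{x'[sv]}(e_s)-\zeta_{x[-(1-s)v]}(e_s),\\
H^3_s(v)&=-D\big(x'[(1-s)v+sv_0],\ y[-sv]\big).
\end{aligned}$$
Since $y'\in W^s(x')$ and $y\in W^s(x)$, we have $H^1_1=H^2_0$ and $H^2_1=H^3_0$. None of these maps vanishes, because a zero would give a point forward asymptotic to both $L$ and $L'$. By the slope bounds, each $F$-component differs from $v$ by at most $R/10+O(\rho)<R$.

By (9), the center component of $H^1_0$ can be deformed linearly to the constant $1$ without creating a zero. Likewise, that of $H^3_1$ can be deformed to $-1$. Concatenating, we obtain a nowhere vanishing map
$$H=(H^c,H^u):[0,1]\times B\to\mathbb R\times F,$$
with $H^c=1$ on the bottom, $H^c=-1$ on the top, and $\langle H^u,v\rangle>0$ for $v\in\partial B$. Then $(-H^c,H^u)$ is a nowhere vanishing vector field on the cylinder that points outward on its boundary. This contradicts Brouwer's theorem and proves the claim.

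Thus every $z$ near $x_*$ in its leaf has a point $w\in W^s(z)\cap W^u_{r_0}(y_*)$, and $w\to y_*$ as $z\to x_*$. Since $x_*\ne y_*$, the pair $(x_*,y_*)$ is flat of some level $m'\ge m$. ∎

## 5. Flat pairs have infinite codimension

Fix a frame and a level $m$. In this section all maps lie in a $C^2$-bounded set, on which the constants $C$ may depend. We embed $M$ in a Euclidean space in order to subtract points, vectors and covectors. Linear maps on tangent spaces are extended by zero on the normal spaces.

### The linearized condition

Let $(x,y)$ be a flat pair for $g$. Let $z\in W^u_{1/m}(x)$ and $w=h(z)$. The orbits of $z$ and $w$ approach each other exponentially in the future. The orbits of $x$ and $z$, and those of $y$ and $w$, do so in the past. Since $\varphi$ is Hölder,
$$|S_n\varphi(p)|\le C+\varepsilon|n|\qquad(p\in\{x,y,z,w\},\ n\in\mathbb Z).\tag{10}$$

Along each of the four orbits, take nonzero covectors $\xi^p_n\in T^*_{p_n}M$ that vanish on $E\oplus F$ and satisfy $\xi^p_{n+1}\circ Dg=\xi^p_n$. Each sequence is unique up to a scalar. Normalize $|\xi_0^w|=1$.

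For each of the three asymptotic pairs of orbits, the hyperplanes $E\oplus F$ approach each other at rate $e^{-\theta\kappa|n|/2}=e^{-2\sigma|n|}$. The difference of the sums $S_n\varphi$ converges at the same rate. We can therefore scale $\xi^z$, $\xi^y$ and then $\xi^x$ so that $|\xi^p_n|\le Ce^{\varepsilon|n|}$ and
$$\begin{aligned}
|\xi_n^w-\xi_n^z|&\le Ce^{-\sigma n}&&(n\ge0),\\
|\xi_n^w-\xi_n^y|+|\xi_n^z-\xi_n^x|&\le Ce^{-\sigma|n|}&&(n\le0).
\end{aligned}\tag{11}$$

For a vector field $X$, write $X^p_n=\xi^p_n(X(p_n))$ and define
$$I_z(X)=\sum_{n\ge1}(X^w_n-X^z_n)+\sum_{n\le0}(X_n^w-X^y_n)-\sum_{n\le0}(X_n^z-X_n^x).\tag{12}$$
Each term of index $n$ is at most $Ce^{-\sigma|n|}\|X\|_{C^1}$ in absolute value. The series, and the limits defining the scalings, converge uniformly. So, up to the choice of the sign of $\xi^w_0$, the number $I_z(X)$ is continuous in $(g,x,y,z)$.

**Lemma 10.** *As $z$ ranges over the interior of $W^u_{1/(2m)}(x)$, the functionals $I_z$ on smooth vector fields span an infinite-dimensional space.*

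*Proof.* Given finitely many points $z^i$, we find $z$ such that $I_z$ is not in the span of the $I_{z^i}$. By invariance of domain, $w=h(z)$ ranges over an open subset of $W^u(y)$. Consider the orbits of
$$x,\quad y,\quad z^i,\quad h(z^i),\quad z,\quad w.$$
We claim that, for almost every $w$ with respect to leaf volume:

1. $w$ is not periodic and lies on none of the other listed orbits;
2. each listed orbit $(p_n)$ satisfies $d(w,p_n)\ge e^{-\sigma|n|/2}$ for all but finitely many $n$.

For (1), the fixed orbits form a countable set, and $w\ne z$. If $w$ is periodic or lies on the orbit of $z$, then $w\sim w_n$ for some $n\ge1$. For fixed $n$, the forward iterates of $g$ are equicontinuous on the set of such $w$, because the sequences $(w_{in})_{i\ge0}$ are uniformly Cauchy. By leafwise expansivity this set is discrete in the leaf. So (1) excludes only countably many points.

For (2), we first prove the stronger bound with $\sigma/4$ in place of $\sigma/2$, for the fixed orbits and for the forward orbit of $w$. For the fixed orbits it follows directly from the Borel–Cantelli lemma.

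For the forward orbit of $w$, cover $g^n(W^u_{r_0}(y))$ with bounded multiplicity by leaf balls of radius $r_0$ centered in it. Their preimages under $g^n$ have diameter at most $2r_0e^{-\kappa n}$. In each preimage, the set $\{w:d(w,w_n)<e^{-\sigma n/4}\}$ is mapped by $g^n$ to a set of diameter $O(e^{-\sigma n/4})$. By bounded distortion along unstable leaves, the union of these sets has volume $O(e^{-\sigma n/4})$. So Borel–Cantelli applies again.

The remaining half-orbits of $z$ and $w$ approach the ones just treated at rate $e^{-\kappa|n|/2}$. This proves the claim.

Fix such a $w$. Let $X_\rho$ be a smooth field supported in $B(w,\rho)$, with $\xi^w_0(X_\rho(w))=1$ and $\|X_\rho\|_{C^1}\le C/\rho$. For small $\rho$, every listed point $p_n\ne w$ in this ball has $e^{-\sigma|n|}\le\rho^2$. Hence
$$I_z(X_\rho)=1+O(\rho),\qquad I_{z^i}(X_\rho)=O(\rho).$$
Letting $\rho\to0$ proves the lemma. ∎

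### Comparing two flat pairs

For small $\delta>0$, put $T=\lceil(2/\sigma)\log(1/\delta)\rceil$. Then
$$e^{-\sigma T}\le\delta^2,\qquad e^{\varepsilon T}\le C\delta^{-1/50}.\tag{13}$$

**Lemma 11.** *Fix $A>0$. Let $(x,y)$ and $(\tilde x,\tilde y)$ be flat pairs for $g$ and $\tilde g$, and let $X$ be a vector field. Points with a tilde are iterated by $\tilde g$. Suppose that:*

- *$\|X\|_{C^1}\le A\delta$ and $\|\tilde g-g-X\circ g\|_{C^0}\le A\delta^2$;*
- *$d(x,\tilde x)\le\delta^2$ and $d(y,\tilde y)\le\delta^2$;*
- *$d(x_n,\tilde x_n)\le2\delta$ and $d(y_n,\tilde y_n)\le2\delta$ for $-T\le n\le0$.*

*If $\delta$ is small enough, then $|I_z(X)|\le C\delta^{3/2}$ for every $z\in W^u_{1/(2m)}(x)$. The constants may depend on $A$, but not on the pairs.*

*Proof.* **Step 1: a point $\tilde z$ that follows $z$.** For $|n|\le T$ we construct $q^n\in W^u(\tilde x_n)$ such that $u_n=\exp_{z_n}^{-1}q^n$ lies in $(E\oplus E^c)(z_n)$. We measure vectors by the sum of the norms of their three components.

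Since $d(\tilde x_{-T},z_{-T})\le3\delta$, sliding $\tilde x_{-T}$ along its leaf gives $q^{-T}$ with $\|u_{-T}\|\le C\delta$.

Given $q^n$, the point $\tilde g(q^n)$ has coordinates $Dg(z_n)u_n+O(\gamma\|u_n\|)+O(\delta)$ in the chart at $z_{n+1}$. Slide it along its leaf to cancel the $F$-component, and call the result $q^{n+1}$. The displacement is $O(\gamma\|u_n\|)+O(\delta)$. Hence
$$\|u_{n+1}\|\le e^{\varphi(z_n)+\varepsilon}\|u_n\|+C\delta.$$
By (10), $\|u_n\|\le CT\delta e^{4\varepsilon T}\le C\delta e^{5\varepsilon T}$. This tends to zero by (13), so the construction stays in the charts.

Set $\tilde z=\tilde g^{-T}(q^T)$. The displacements are contracted geometrically under backward iteration, so
$$d(z_n,\tilde z_n)\le C\delta e^{5\varepsilon T}\qquad(|n|\le T).$$
We have $d^u(\tilde z_{-T},\tilde x_{-T})=o(1)$, and $d(\tilde z_n,\tilde x_n)\le1/(2m)+o(1)$ for $-T\le n\le0$. Induction with (4) gives $\tilde z\in W^u_{1/m}(\tilde x)$. Thus $\tilde w=\tilde h(\tilde z)$ is defined.

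**Step 2: $\tilde w$ follows $w$.** Compare $w,\tilde w$ with $z,\tilde z$ for $n\ge0$, and with $y,\tilde y$ for $n\le0$. This gives $d(w_n,\tilde w_n)\le3r_0$ for $|n|\le T$. It also gives $d(w_n,\tilde w_n)\le C\delta e^{5\varepsilon T}$ for $n=\pm T$.

Apply (5) to the orbit $(w_n)$ and the $C\delta$-pseudo-orbit $(\tilde w_n)$. By (10), products of the factors $e^{\varphi(w_n)-\varepsilon}$ over subintervals of $[-T,T]$ lie between $C^{-1}e^{-4\varepsilon T}$ and $Ce^{4\varepsilon T}$. Iterating from $-T$ to $n$ bounds $t_n-\alpha s_n$ from below, and iterating from $n$ to $T$ bounds it from above. Using both $\alpha=1$ and $\alpha=2$, we obtain
$$d(w_n,\tilde w_n)\le C\delta e^{9\varepsilon T}\qquad(|n|\le T).$$

**Step 3: linearization.** Put $v^p_n=\tilde p_n-p_n$. Taylor's formula gives
$$\xi^p_n(v^p_n)-\xi^p_{n-1}(v^p_{n-1})=X_n^p+O(\delta^2e^{19\varepsilon T}).$$
This holds for $-T<n\le T$ if $p\in\{z,w\}$, and for $-T<n\le0$ if $p\in\{x,y\}$.

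Truncating (12) to $-T<n\le T$ changes it by $O(\delta^2)$. The truncated sum telescopes. With $c^p_n=\xi_n^p(v_n^p)$, we get
$$I_z(X)=(c_T^w-c_T^z)-(c_{-T}^w-c_{-T}^y)+(c_{-T}^z-c_{-T}^x)-c_0^y+c_0^x+O(\delta^2e^{20\varepsilon T}).$$
In each bracket the two covectors differ by $O(e^{-\sigma T})$, by (11), and the two vectors differ by $O(e^{-\kappa T/2})$. So each bracket is $O(\delta^2)$. By hypothesis, $c^x_0$ and $c^y_0$ are also $O(\delta^2)$. Finally, $e^{20\varepsilon T}\le C\delta^{-2/5}$ by (13). ∎

### Parameter exclusion

**Proposition 12.** *Every smooth family $(f_a)_{a\in[0,1]^\ell}$ is a $C^\infty$ limit of families that avoid $\mathcal B_m$.*

*Proof.* For small $\delta$, let $\mathcal N_\delta$ be a maximal $\delta$-separated subset of $M$. Choose $P_1$, independent of $\delta$, bounding the number of its points in any ball of radius $(\Delta+3)\delta$. Set
$$D_0=2\ell+6\nu+(4/\sigma)\log P_1,$$
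and fix an integer $J>2D_0$.

**The perturbations.** The set of triples $(a,x,y)$ such that $(x,y)$ is a flat pair for $f_a$ is compact. If it is empty, there is nothing to prove. For each such triple, Lemma 10 gives $J$ points and $J$ smooth fields on which the corresponding functionals form an invertible matrix. By continuity, the same fields work for nearby flat pairs of $C^2$-nearby maps, using nearby points, with a uniform bound on the inverse matrix.

Take a finite subcover and collect all the fields as $X_1,\dots,X_N$. For $t\in\mathbb R^N$ let $X_t=\sum t_iX_i$. Rescale the fields so that $\|X_t\|_{C^0}\le|t|$. Let $\Phi_t$ be the time-one map of $X_t$, and put $g_{a,t}=\Phi_t\circ f_a$.

Flatness is a closed condition, so for small $t$ the finite cover also applies to all flat pairs of the maps $g_{a,t}$. Thus there is $c>0$ such that each of these pairs $(x,y)$ has points $z^1,\dots,z^J\in W^u_{1/(2m)}(x)$ for which the linear map
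$$\mathbb R^N\to\mathbb R^J,\qquad u\mapsto\big(I_{z^i}(X_u)\big)_{i\le J}\tag{14}$$
has $J$ singular values at least $c$.

**Classes of bad parameters.** Call $t$ *bad* if $|t|\le\delta$ and some $g_{a,t}$ has a flat pair $(x,y)$. For each bad $t$, choose one such triple $(a,x,y)$ and record:

- the cells containing $a$, $x$ and $y$, in fixed partitions of $[0,1]^\ell$ and $M$ into $O(\delta^{-2\ell})$ and $O(\delta^{-2\nu})$ cells of diameter at most $\delta^2$;
- for each $-T\le n\le0$, a point of $\mathcal N_\delta$ within $\delta$ of $x_n$, and one within $\delta$ of $y_n$.

Fix a parameter $a_0$ in the cell of $a$. For small $\delta$, the map $g_{a,t}$ is $2\delta$-close to $f_{a_0}$. So each recorded net point lies within $(\Delta+3)\delta$ of the $f_{a_0}$-image of the preceding one. The number of possible records is therefore at most
$$C\delta^{-2\ell-4\nu}\big(\delta^{-\nu}P_1^T\big)^2\le C\delta^{-D_0}.$$
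The exponent $D_0$ does not depend on $J$ or $N$.

Let $t$ and $\tilde t$ be bad parameters with the same record. Then
$$g_{\tilde a,\tilde t}=g_{a,t}+X_{\tilde t-t}\circ g_{a,t}+O(\delta^2),$$
and Lemma 11 applies. It shows that the map (14) associated with $t$ sends $\tilde t-t$ to a vector of size $O(\delta^{3/2})$.

Hence the bad parameters with a given record lie within $C\delta^{3/2}$ of an affine subspace of codimension $J$. They occupy a proportion at most $C\delta^{J/2}$ of the ball $\{|t|\le\delta\}$.

Summing over records, the bad parameters occupy a proportion at most $C\delta^{J/2-D_0}$, which tends to zero. So there are arbitrarily small $t$ such that $g_{a,t}\notin\mathcal B_m$ for every $a$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Each $\mathcal B_m$ is $C^1$-closed and the parameter cube is compact. So the $C^r$ families that avoid $\mathcal B_m$ form an open set. This set is dense by Proposition 12, since smooth families are dense. Baire's theorem gives (a). Statements (b) and (c) follow from Propositions 5 and 9. ∎

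Let $N(f)$ be the number of quasi-attractors of $f$. Finitely many distinct quasi-attractors have pairwise disjoint trapping neighborhoods. These remain trapping for nearby maps, and every trapping region contains a quasi-attractor. So $N$ is lower semicontinuous, and each set $\{N\le n\}$ is closed.

**Proof of Corollary 2.** By Theorem 1(a) and (b), the closed sets $\{N\le n\}$ cover a residual subset of $\mathrm{PH}^r_k$. By Baire's theorem, the union of their interiors is dense. A locally bounded, integer-valued, lower semicontinuous function is locally constant on an open and dense set. This proves (i).

For (ii), let $\mathcal O\subset\mathrm{PH}^1_1$ be the set of maps having a $C^1$-neighborhood on which $N$ is bounded. It is $C^1$-open, and it contains $\mathrm{PH}_1^1\setminus\mathcal E$ by Theorem 1(c). By Theorem 1(a), the $C^r$ families with values in $\mathcal O$ are open and dense among families in $\mathrm{PH}^r_1$. By compactness, $N$ is bounded on each of them. ∎

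**Proof of Corollary 3.** We use the theorem of Crovisier, Sambarino and Yang [CSY], in the form given in [CPS, Theorem 3.1 and Remark 3.2]. For generic $f\in\mathrm{Diff}^1(M)\setminus\overline{\mathcal T}$, every chain-recurrence class has a splitting as in (1), except that $E^u$ may be zero. If $E^u=0$, the class is a sink or a Hausdorff limit of sinks.

Take such an $f$ outside $\mathcal E$, with finitely many sinks. Suppose that it has infinitely many quasi-attractors $Q_j$. A subsequence converges to a chain-transitive set, which is contained in a chain-recurrence class $C$. This class is neither a sink nor a limit of sinks, so it is of type $k$ for some $k$. The maximal invariant set in a small compact neighborhood of $C$ is also of type $k$, and it contains infinitely many $Q_j$. This contradicts Theorem 1(b).

For the second statement, let $\mathcal O'$ be the $C^1$-interior of $\{N<\infty\}$ and put $\mathcal W=\mathrm{Diff}^1(M)\setminus\overline{\mathcal T\cup\mathcal O'}$. The closed sets $\{N\le n\}$ have empty interior in $\mathcal W$. So a generic map in $\mathcal W$ has infinitely many quasi-attractors, and hence infinitely many sinks. The required open and dense set is $(\mathcal O'\setminus\overline{\mathcal T})\cup\mathcal W$. ∎
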